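# Glauber dynamics detects communities down to the Kesten–Stigum threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that single-site Glauber dynamics, run at a fixed temperature from uniformly random spins, achieves weak recovery in the sparse stochastic block model everywhere above the Kesten–Stigum threshold. This holds for any number of communities, assortative or not, and needs only slightly more than $n^2$ updates. The best previous result required two communities and a sufficiently large signal-to-noise ratio. We also find the exact temperature at which recovery begins. The proof adapts the signature-and-gap argument that Bhamidi et al. used to prove slow mixing for modularity.

## 1. Introduction

### The model and the chain

Fix $k\ge2$, $d>1$, a positive probability vector $(p_a)_{a\in[k]}$, and a symmetric nonnegative matrix $K$ with $\sum_bK_{ab}p_b=1$ for all $a$. Let $\sigma:[n]\to[k]$ satisfy $|\sigma^{-1}(a)|/n\to p_a$. The stochastic block model $G=([n],E)$ contains each edge $ij$ independently with probability $q_{ij}=dK_{\sigma_i\sigma_j}/n$.

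The Markov matrix $(K_{ab}p_b)$ is self-adjoint on $L^2(p)$. Let $\Theta$ be its set of eigenvalues on mean-zero functions. The model is *above the Kesten–Stigum (KS) threshold* if $d\theta^2>1$ for some $\theta\in\Theta$.

The *signature* of $x\in\{\pm1\}^n$ is $s=(s_a)_{a\in[k]}$, where $s_a$ is the average of $x$ over community $a$. Put
$$\bar s=\sum_ap_as_a,\qquad \operatorname{ov}(x)=\Big(\sum_ap_a(s_a-\bar s)^2\Big)^{1/2}.$$
*Weak recovery* means finding $x$ with $\operatorname{ov}(x)\ge\varepsilon$ with high probability, for a fixed $\varepsilon>0$. For two equal communities labelled $\pm1$, we have $\operatorname{ov}(x)=|\langle x,\sigma\rangle|/n+o(1)$.

Fix $\beta,\gamma\in\mathbb R$. Write $\tau=\tanh\beta$ and $M(x)=\sum_ix_i$, and define
$$\pi(x)\propto\exp\Big(\beta\sum_{ij\in E}x_ix_j-\frac{\gamma}{2n}M(x)^2\Big).$$
In the *Glauber dynamics* $X_t$, each vertex has a rate-one Poisson clock. When it rings, the spin is resampled from its conditional law under $\pi$. We take $X_0$ uniform and independent of $G$. Probabilities are over both the graph and the chain.

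### Results

**Theorem 1.** Suppose $0<d\tau^2<1$ and $\gamma>d\tau-1$. Let $\kappa=\max_{\theta\in\Theta}d\theta\tau$.

(a) If $\kappa>1$, there is $\varepsilon>0$ such that, whenever $T_n/n\to\infty$ and $t$ is uniform in $[0,T_n]$,
$$\mathbb P(\operatorname{ov}(X_t)\ge\varepsilon)\to1.$$

(b) If $\kappa<1$, then $\sup_{t\ge0}\mathbb P(\operatorname{ov}(X_t)\ge\varepsilon)\to0$ for every $\varepsilon>0$.

If $d\theta^2>1$, we can take $\gamma=d\tau$ and choose $\tau$ with the sign of $\theta$ and
$$\frac1{d|\theta|}<|\tau|<\frac1{\sqrt d}.$$
Thus **Glauber dynamics achieves weak recovery everywhere above the KS threshold**. It uses $n^2\omega_n$ updates, where $\omega_n\to\infty$ arbitrarily slowly.

For two symmetric communities the threshold is optimal, since weak recovery is impossible when $d\theta^2\le1$ [MNS15]. In general the KS threshold is the conjectured limit of efficient algorithms [DKMZ].

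**Theorem 2.** For $\beta>0$, Theorem 1(a) also holds for $\pi(x)\propto\exp(2\beta|E|\operatorname{mod}(x))$, where $\operatorname{mod}(x)$ is the Newman–Girvan modularity of the two-part partition $x$.

### Previous work

Decelle, Krzakala, Moore and Zdeborová [DKMZ] predicted the threshold and observed numerically that Gibbs sampling matches belief propagation. Zhang and Moore [ZM] predicted a retrieval phase for modularity by the cavity method. The threshold has been attained rigorously by path-counting, spectral and message-passing algorithms [Mas, MNS18, BLM, AS], and recently by the Bethe Hessian [DM, HHMRS].

Much less was known for local Markov chains. The analysis of the Metropolis algorithm by Jerrum and Sorkin [JS] needs polynomially large degrees. At constant degree, the best result I know is due to Liu, Mohanty, Raghavendra, Rajaraman and Wu [LMRRW]. They study the chain above with $\gamma=d\beta$, for two symmetric communities. They prove a linear expected overlap after $\widetilde O(n^{5+o_d(1)})$ steps, provided $d\theta^2$ exceeds a sufficiently large constant. They ask whether (annealed) Glauber dynamics is computationally optimal for the $k$-community model.

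Theorem 1 settles the threshold form of that question. It covers their choice $\gamma=d\beta$ whenever $\beta>0$ or $d\ge2$. Their result allows an arbitrary initial state, whereas ours uses a random one. We do not claim Bayes-optimal accuracy.

For the dense analogue, the spiked Wigner model, Rajaraman and Wu [RW] reach the sharp threshold conditionally on a mixing conjecture for the Sherrington–Kirkpatrick model with an external field. Du, Huang, Mohanty and Rajaraman [DHMR] explain that their zero-field result up to criticality does not complete that argument. Our proof needs no global mixing estimate on $G$.

### The method

Bhamidi et al. [BGH+] reduce the modularity landscape to a quadratic function of the signature. They find a gap of low weight, and use stationarity to show that a suitably started chain avoids it. We use this scheme to prove that a chain succeeds.

At bounded degree the signature no longer determines the score of a configuration, but it does control its expected Gibbs weight. The proof has three parts.

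1. **A gap (Section 4).** Configurations with small overlap have exponentially small total weight, unless their local statistics resemble the free Ising measure on a tree.
2. **The chain avoids the gap (Section 5).** After a short time, most of its law is dominated by $e^{o(n)}$ times the Gibbs weight.
3. **The chain cannot stay on the uninformative side (Sections 3 and 6).** When $\kappa>1$, a local statistic certifies that the free measure is unstable in the direction of the communities.

## 2. Preliminaries and estimates on the tree

Constants $C,c>0$ may depend on the fixed parameters. For a function of spins, let $\partial_if=\frac12(f|_{x_i=1}-f|_{x_i=-1})$. Put
$$m_i=\tanh\Big(\beta\sum_{j\sim i}x_j\Big),\qquad V_i=1-m_i^2.$$
The *pure* dynamics is the chain with $\gamma=0$. Its generator is $Lf=-\sum_i(x_i-m_i)\partial_if$, and its semigroup is $P_t$. Let $Y_t$ be the pure dynamics from independent uniform spins. All chains are constructed from clocks and independent uniform marks.

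For Glauber dynamics with stationary law $\pi$, the Dirichlet form is $\mathcal E(f)=\sum_i\pi[\operatorname{Var}_\pi(x_i\mid x_{-i})(\partial_if)^2]$. If $\nu_t$ is the law at time $t$ and $g_t=\sqrt{\nu_t/\pi}$, then $\frac{d}{dt}\mathrm{KL}(\nu_t\|\pi)\le-4\mathcal E(g_t)$. Hence, given $G$, both $X$ and $Y$ satisfy
$$\int_0^\infty\mathcal E(g_t)\,dt\le C(|E|+n).\tag{1}$$

Let $\mathcal T$ be the Poisson$(d)$ Galton–Watson tree with root $o$. Write $|i|$ for depth, and $B_r(i),S_r(i)$ for balls and spheres, omitting the centre when it is $o$. The *free measure* $\mu$ gives $o$ a uniform spin, and each child copies its parent with probability $(1+\tau)/2$. Independently, labels $\sigma$ follow the stationary chain $(K_{ab}p_b)$ down the tree.

Flipping the spins at odd depths changes the sign of $\beta$. We may therefore assume $\beta>0$ for the rest of this section. We use three standard facts, valid with arbitrary external fields and pinned spins.

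* **(F1)** Changing a neighbour's spin changes a vertex's conditional probability of $+$ by at most $\tau$. Sampling outwards from a disagreement therefore spreads it to a given vertex at distance $l$ with probability at most $\tau^l$. In particular, $0\le\operatorname{Cov}(x_i,x_j)\le\tau^{\operatorname{dist}(i,j)}$.
* **(F2)** Effective fields cross an edge by the odd, increasing, $\tau$-Lipschitz map $h\mapsto\operatorname{artanh}(\tau\tanh h)$. So the effective field $h$ at distance $l$ from a pinned spin $j$ satisfies $0\le\partial_jh\le\beta\tau^{l-1}$.
* **(F3)** Ferromagnetic Ising measures are positively associated (FKG). For any positively associated law, if $f=f(x_J)$ and $0\le\partial_jf\le c$ for all $j\in J$, then $\operatorname{Var}f\le c^2\operatorname{Var}\sum_{j\in J}x_j$. This is Newman's inequality: both functions $c\sum_Jx_j\pm f$ are increasing, so their covariance is nonnegative.

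We have $\mathbb E\sum_{i,j\in S_R}\tau^{\operatorname{dist}(i,j)}=d^R\sum_{l=0}^R(d\tau^2)^l\le Cd^R$. Thus (F1)–(F3) give, for any $U\subseteq B_{R-1}$ chosen independently of the spins given $\mathcal T$,
$$\mathbb E\big[\mu(x_o\mid x_U,x_{S_R})-\mu(x_o\mid x_U)\big]^2\le C(d\tau^2)^R.\tag{2}$$

Let $Z_j(u)$ count the descendants of $u$ at distance $j$. Put $W(u)=\sup_jZ_j(u)/d^j$ and $W=W(o)$.

**Lemma 3.** $W$ has all exponential moments. Consequently, for each $\alpha>0$ and all large $R$,
$$\mathbb P\big(\max_{u\in B_R}W(u)>\alpha R\big)\le e^{-R}.$$

*Proof.* The functions $\phi_j(\lambda)=\log\mathbb Ee^{\lambda Z_j(o)/d^j}$ satisfy $\phi_{j+1}(\lambda)=d(e^{\phi_j(\lambda/d)}-1)$. By induction, $\phi_j(\lambda)\le\lambda+4\lambda^2/(d-1)$ for small $\lambda\ge0$. The recursion then gives $\sup_j\phi_j(\lambda)<\infty$ for every $\lambda\geq 0$. Doob's inequality gives $\mathbb P(W>y)\le C_\lambda e^{-\lambda y}$. Finish with a union bound, using $\mathbb E|B_R|\le Cd^R$. ∎

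**Lemma 4.** $A(t):=\mathbb E\,\mu(x_oP_tx_o)$ decays faster than every power of $t$.

*Proof.* We adapt the block argument of [BKMP]. Fix $\eta>0$. Let $\alpha>0$ be small, and put $\ell=\lceil\alpha R\rceil$ and $\rho=\tau\sqrt d<1$. For large $R$, with probability at least $1-2e^{-R}$:

(i) $W(u)\le(1-\rho)^2\ell/2$ for all $u\in B_R$;

(ii) on every descending path that starts in $B_R$ and has at most $\ell$ vertices, the total number of children is at most $\eta R$.

Part (i) is Lemma 3. By the exponential Markov inequality, (ii) fails with probability at most $Cd^R\ell C_\lambda^\ell e^{-\lambda\eta R}$. Take $\lambda=(\log d+3)/\eta$, and then take $\alpha$ so small that $C_\lambda^\alpha\le e$ and $\alpha\log d<\eta$.

Assume (i) and (ii). We bound the spectral gap in $\Lambda=B_{R-1}$ under an arbitrary boundary condition.

*Block dynamics.* For each $u\in\Lambda$, take the block consisting of $u$ and its descendants in $\Lambda$ at distance less than $\ell$. Add the blocks $B_0,\dots,B_{\ell-2}$. Every vertex then lies in exactly $\ell$ blocks. Resample each block at rate one, and give a disagreement at $u$ the weight $d^{-|u|/2}$.

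A single disagreement at $u$ disappears at rate $\ell$. The blocks adjacent to $u$ that do not contain it are disjoint. By (F1) and (i), they create new weight at rate at most
$$d^{-|u|/2}\sum_{i,j\ge0}\tau^{i+j}d^{(i-j)/2}\cdot\tfrac12(1-\rho)^2\ell\, d^j=\tfrac\ell2\,d^{-|u|/2},$$
where $i$ counts steps up and $j$ counts steps down. By path coupling, the block dynamics has spectral gap at least $\ell/2$ [LP, Chapters 13–14].

*Inside a block.* Order a block $Q$ by depth-first search. By (ii), at most $\eta R$ edges of $Q$ leave any initial segment. Exchanging that segment between two configurations changes the product of their probabilities by a factor at most $e^{4\beta\eta R}$. Interpolating between two independent samples, one coordinate at a time, gives
$$\operatorname{Var}_Qf\le2|Q|e^{4\beta\eta R}\sum_{i\in Q}\mathbb E_Q(\partial_if)^2.$$
Also $V_i\ge e^{-2\beta(\eta R+1)}$, and $|Q|\le\ell^2d^\ell\le e^{\eta R}$ for large $R$. So the single-site dynamics $P^\Lambda_t$ in $\Lambda$ has gap at least $e^{-C\eta R}$, with $C$ independent of $\eta$.

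*Censoring.* Both semigroups preserve increasing functions. Hence, as in the censoring inequalities of Peres–Winkler and Fill–Kahn,
$$\frac d{dy}\mu\big(P_yx_o\cdot P^\Lambda_{t-y}x_o\big)=-\sum_{i\notin\Lambda}\mu\big(V_i\,\partial_iP_yx_o\,\partial_iP^\Lambda_{t-y}x_o\big)\le0.$$
Thus $\mu(x_oP_tx_o)\le\mu(x_oP_t^\Lambda x_o)$. Using (2) with $U=\emptyset$,
$$A(t)\le C(d\tau^2)^R+\exp(-te^{-C\eta R})+2e^{-R}.$$
Take $R=\lfloor\log t/(2C\eta)\rfloor$. Since $\eta$ was arbitrary, the lemma follows. ∎

For $r<R$ and $u\in S_r$, let $h_u^R(x)$ be the effective field exerted on $u$ by its descendants when the spins on $S_R$ are pinned to $x$.

**Lemma 5.** For each fixed $r$,
$$\lim_{R\to\infty}\ \sup_{t\ge0}\ \mathbb E\min\Big\{1,\sum_{u\in S_r}h_u^R(Y_t)^2\Big\}=0.$$

*Proof.* Write $Y=Y_t$. Given the tree and the clocks, $Y$ is an increasing function of independent variables, so it is positively associated. Its conditional law is also invariant under a global flip. Each $h_u^R$ is odd, and different $u$ involve disjoint parts of $S_R$. So (F2), (F3) and nonnegativity of covariances give
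$$\mathbb E\Big[\sum_uh_u^R(Y)^2\Bigm|\mathcal T\Big]\le\beta^2\tau^{2(R-r-1)}\Sigma_R,\qquad\Sigma_R:=\operatorname{Var}\Big(\sum_{j\in S_R}Y_j\Bigm|\mathcal T\Big).\tag{3}$$

We bound $\Sigma_R$ by a version of correlation decay for factors of i.i.d. [BSV]. Given $\mathcal T$, take the Hoeffding decomposition $Y_j=\sum_JY_{j,J}$ with respect to the independent randomness at the vertices. Here $J$ ranges over finite nonempty vertex sets. Put
$$g(j,u)=\Big(\sum_{J\ni u}\|Y_{j,J}\|_2^2/|J|\Big)^{1/2}.$$
Then $\sum_ug(j,u)^2=1$. Orthogonality and the triangle inequality give $\Sigma_R\le\sum_u\big(\sum_{j\in S_R}g(j,u)\big)^2$.

Let $N=R(R+1)$. Call $i$ *good* if $|S_l(u)|\le Nd^l$ for all $u\in B_R(i)$ and $l\le R$. By Lemma 3, $o$ is good with probability at least $1-e^{-R}$. The tree $\mathcal T$ is unimodular, so the mass transport principle gives
$$\mathbb E[\mathbf 1_{o\text{ good}}\Sigma_R]\le\mathbb E\sum_{i\text{ good}}\Big(\sum_{j\in S_R(i)}g(j,o)\Big)^2.$$

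Split the inner sum according to the number $l$ of upward steps from $i$ to $j$. For fixed $l$, each good $i$ has at most $Nd^{R-l}$ partners $j$, and each $j$ has at most $Nd^l$ good partners $i$. By Cauchy–Schwarz, the right side is at most
$$(R+1)^2N^2d^R\,\mathbb E\sum_jg(j,o)^2=(R+1)^2N^2d^R.$$
The equality is mass transport again. By (3), the expectation in the lemma is at most $e^{-R}+C_rR^6(d\tau^2)^R$. ∎

## 3. A local certificate of instability

A *local rule* with parameters $r,D\ge1$ is a family
$$a_i=\mathbf 1\{\text{all vertices of }B_r(i)\text{ have degree}\le D\}\cdot\varphi\big(B_r(i),\sigma|_{B_r(i)},x|_{B_r(i)}\big),$$
where $\varphi$ is bounded, invariant under rooted isomorphisms, and does not depend on $x_i$. Call $i$ *active* if the indicator equals one. Define
$$\psi_i=\psi_i(a)=a_iV_i\sum_j\partial_i\big[a_j(x_j-m_j)\big].$$

For the Ising measure on a finite graph, integration by parts shows that $\sum_i\psi_i$ has the same mean as $\big(\sum_ia_i(x_i-m_i)\big)^2$. Its mean is therefore nonnegative. On the infinite tree this positivity can fail.

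**Proposition 6.** If $\kappa>1$, there is a local rule such that, on $\mathcal T$ with $x\sim\mu$,
$$\mathbb E\psi_o<0\qquad\text{and}\qquad\mathbb E[a_o\mid\mathcal T,x]=0.$$

*Proof.* Choose $\theta\in\Theta$ with $d\theta\tau=\kappa$, and an eigenfunction $\xi$ of mean zero and variance one. Write $\xi_j=\xi(\sigma_j)$, so that $\mathbb E[\xi_o\xi_j\mid\mathcal T,x]=\theta^{|j|}$. First consider the nonlocal family
$$a_i^t=\sum_j\xi_j\,\partial_iP_tx_j.$$

*Convergence.* For $x_i$ to influence the spin at $j$ by time $t$, the clocks along the path from $i$ to $j$ must ring in order. Hence $|\partial_iP_tx_j|\le t^l/l!$, where $l=\operatorname{dist}(i,j)$. Also $\|\partial_o\partial_if\|_\infty\le(\|\partial_of\|_\infty\|\partial_if\|_\infty)^{1/2}$. It follows that, locally uniformly in $t$,
$$|a_o^t|\le C_tW,\qquad\big|\partial_o[(x_i-m_i)\partial_iP_tx_j]\big|\le C_t(2d)^{-|i|-|j|}.\tag{4}$$
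Since $\sum_i(2d)^{-|i|}\le2W$, all the sums below are dominated by $C_tW^3$, which is integrable. The usual semigroup identities pass to $\mathcal T$ from finite balls, on which $\mu$ is the reversible measure.

*A negative value.* The backward equation gives $\frac d{dt}a_o^t=-\sum_i\partial_o[a_i^t(x_i-m_i)]$. Therefore
$$\frac d{dt}\mathbb E[V_o(a_o^t)^2]=-2\,\mathbb E\psi_o(a^t).$$
Suppose $\mathbb E\psi_o(a^t)\ge0$ for all $t$. Since $a_o^0=\xi_o$, we get $\mathbb E[V_o(a_o^t)^2]\le1$ for all $t$. By Cauchy–Schwarz,
$$1\ge\mathbb E[\xi_oV_oa_o^t]=\mathbb E\sum_j\theta^{|j|}\mu(V_o\,\partial_oP_tx_j).$$

Every summand is nonnegative. This follows from $\theta\tau>0$ and monotonicity of the dynamics, after flipping the odd levels if $\tau<0$. Moreover, by reversibility,
$$\mu(V_o\,\partial_oP_tx_j)=\mu\big((x_o-m_o)P_tx_j\big)=-\frac d{dt}\mu(x_oP_tx_j).$$

Keep only the terms with $j\in S_l$, and integrate over $[0,T]$. Use $\mu(x_ox_j)=\tau^l$, $|\mu(x_oP_Tx_j)|\le\mu(x_oP_{2T}x_o)^{1/2}$ and $\mathbb E|S_l|^2\le Cd^{2l}$. This gives
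$$T\ge\kappa^l-Cd^lA(2T)^{1/2}.$$
Take $T=\kappa^{l/2}$ and let $l\to\infty$. The last term tends to zero by Lemma 4, which is a contradiction. So $\mathbb E\psi_o(a^t)<0$ for some $t$.

*Localisation.* In the definition of $a_i^t$, restrict the sum to $j\in B_r(i)$ and use the dynamics on the induced graph $B_r(i)$. Multiply by the degree indicator. The result is a local rule, and the bounds (4) still hold. By dominated convergence, letting $D\to\infty$ and then $r\to\infty$, some such rule has $\mathbb E\psi_o<0$.

This rule is linear in the $\xi_j$, with coefficients that depend only on $(\mathcal T,x)$. Its conditional mean is therefore zero. ∎

The rule depends on the hidden labels, but it is used only in the analysis.

## 4. The signature landscape and its gap

Define the weight
$$w(x)=2^{-n}e^{-\gamma M(x)^2/2n}\prod_{ij\in E}(1+\tau x_ix_j).$$
It is proportional to $\pi$, so it is an invariant measure for the chain. Uniformly in $x$,
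$$\mathbb E\prod_{ij\in E}(1+\tau x_ix_j)=\prod_{i<j}(1+\tau q_{ij}x_ix_j)\le\exp\Big(\frac n2\big(d\tau\bar s^2+\kappa\operatorname{ov}^2\big)+o(n)\Big).$$
By Hoeffding's inequality, the fraction of configurations with a given signature is at most $\exp(-\frac n2(\bar s^2+\operatorname{ov}^2)+o(n))$. There are only polynomially many signatures. So for any set $\mathcal S$ of signatures,
$$\mathbb E\,w\{x:s(x)\in\mathcal S\}\le\exp\big(n\sup_{\mathcal S}J+o(n)\big),\qquad J(s)=-\frac b2\bar s^2+\frac{\kappa-1}2\operatorname{ov}^2,\tag{5}$$
where $b=1+\gamma-d\tau>0$.

Suppose now that $\kappa>1$. Fix the rule from Proposition 6, and write $\mathbb E\psi_o=-2c_0$. Call $x$ *$\delta$-typical* in $G$ if
$$|M(x)|\le\delta n,\qquad\Big|\sum_ia_iV_i\Big|\le\delta n,\qquad\sum_i\psi_i\le-c_0n.$$

**Proposition 7 (the gap).** For every $\delta>0$ there are $\varepsilon,c>0$ such that
$$\Gamma=\{x:\operatorname{ov}(x)\le2\varepsilon,\ x\text{ is not }\delta\text{-typical}\}$$
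satisfies $\mathbb E\,w(\Gamma)\le e^{-cn}$ for large $n$.

*Proof.* We use planting, as in [AC]. Let $\mathbb P_x$ be the law of $G$ tilted by $w(x)$, so that
$$\mathbb E[w(x)\mathbf 1_{x\in\Gamma}]=\mathbb E[w(x)]\,\mathbb P_x(x\in\Gamma).$$
Under $\mathbb P_x$ the edges are independent, with probabilities $(1+O(1/n))\,q_{ij}(1+\tau x_ix_j)$.

Along any sequence with $s(x)\to0$, the marked graph $(G,\sigma,x)$ under $\mathbb P_x$ converges locally to a Poisson branching process. A vertex of type $(a,y)$ has children of type $(a',y')$ at intensity $dK_{aa'}p_{a'}(1+\tau yy')/2$. This process is exactly $\mathcal T$ with independent labels and free spins. So the $\mathbb P_x$-means of the bounded local statistics $n^{-1}\sum_ia_iV_i$ and $n^{-1}\sum_i\psi_i$ tend to $0$ and $-2c_0$.

Both sums change by $O(1)$ when an edge is added. Indeed, their nonzero terms involve active vertices, or pairs of active vertices within distance $r$. Adding an edge activates no vertex, and only boundedly many active vertices lie within distance $r$ of its endpoints.

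For either sum $\Phi$, expose the edges one at a time. The martingale increments have the form $c_e(\mathbf 1_{e\in E}-\mathbb P_x(e\in E))$, with $c_e$ predictable and bounded. Edge probabilities are $O(1/n)$, so $\log\mathbb E_xe^{\lambda(\Phi-\mathbb E_x\Phi)}\le C\lambda^2n$ for small $|\lambda|$. Consequently there are $\eta,c_1>0$ such that, for large $n$,
$$\mathbb P_x(x\text{ is not }\delta\text{-typical})\le e^{-c_1n}\qquad\text{whenever }|\bar s|,\operatorname{ov}(x)\le\eta.\tag{6}$$

Take $2\varepsilon\le\eta$. By (5) and (6), the part of $\Gamma$ with $|\bar s|\le\eta$ has expected weight at most $\exp(n(2\kappa\varepsilon^2-c_1)+o(n))$. By (5), the rest has expected weight at most $\exp(n(2\kappa\varepsilon^2-b\eta^2/2)+o(n))$. Choose $\varepsilon$ small. ∎

## 5. The dynamics avoids sets of small weight

This section makes no assumption on $\kappa$.

**Proposition 8.** There are deterministic times $t_0=o(\log\log n)$ with the following property. If $\Gamma=\Gamma(G,\sigma)$ is any set of configurations with $\mathbb E\,w(\Gamma)\le e^{-cn}$, for a fixed $c>0$, then
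$$\sup_{t\ge t_0}\mathbb P(X_t\in\Gamma)\to0.$$

*Proof.* We compute the energy and entropy of the chain at time $t_0$, and deduce a pointwise bound on its law.

**Step 1: removing the penalty.** We claim that, uniformly for $t\le L_n$, where $L_n=o(\log\log n)$,
$$\mathbb E\|X_t-Y_t\|_1=o(n),\qquad\mathbb E\|s(X_t)\|_1=o(1).\tag{7}$$
With high probability the maximum degree $\Delta$ is at most $2\log n/\log\log n$, so $e^{C\Delta t}=n^{o(1)}$. Condition on such a graph.

Resampling all the randomness at one vertex changes $Y_t$ on a set whose size is dominated by a Yule process of rate $\Delta$. Its second moment is at most $2e^{2\Delta t}$. By Efron–Stein and flip symmetry,
$$\mathbb E\langle z,Y_t\rangle^2\le4ne^{2\Delta t}\|z\|_\infty^2\qquad\text{for every fixed }z\in\mathbb R^n.\tag{8}$$

Run $X$ and $Y$ with the same randomness, and let $N_t$ be the expected number of disagreements. An update at $i$ creates a disagreement with probability at most $|\gamma|(|M(X_t)|+1)/n$, unless a neighbour of $i$ already disagrees. Hence
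$$N_t'\le(\Delta+2|\gamma|)N_t+|\gamma|\big(\mathbb E|M(Y_t)|+1\big).$$
Grönwall's inequality and (8) give $N_t\le n^{1/2+o(1)}$. Together with (8), this proves (7).

**Step 2: choosing $t_0$.** Let $i$ be a uniform vertex. For fixed $R$ and $T$, the law of $(B_R(i),Y_t|_{B_R(i)})$ approaches its counterpart on $\mathcal T$, uniformly in $t\le T$. This follows from local convergence of $G$, because the expected number of length-$l$ paths into the ball whose clocks ring in order is at most $C_R(CT)^l/l!$.

By diagonalisation, choose $L_n\to\infty$ with $L_n=o(\log\log n)$ so that this convergence is uniform in $t\le L_n$ for every fixed $R$. By (1) applied to $Y$, some deterministic $t_0\le L_n$ satisfies $\mathbb E\,\mathcal E(g_{t_0})=o(n)$. Write $Y=Y_{t_0}$ and $g=g_{t_0}$, and let $\nu$ be the law of $Y$ given $G$.

Let $\nu^\Lambda$ be obtained from $\nu$ by resampling $\Lambda$ from the pure Ising measure $\pi^0$. By Cauchy–Schwarz and the Poincaré inequality in $\Lambda$,
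$$\|\nu-\nu^\Lambda\|_{TV}^2\le4\pi^0(\operatorname{Var}_\Lambda g)\le C_\Lambda\sum_{j\in\Lambda}\pi^0\big(V_j(\partial_jg)^2\big).$$
Here $C_\Lambda$ depends only on $|\Lambda|$ and the degrees in $\Lambda$. Sum over the vertices whose $R$-ball has all degrees at most $D'$. Each $j$ is counted boundedly often. Letting $n\to\infty$ and then $D'\to\infty$ gives, for each fixed $R$,
$$\mathbb E\max_{\Lambda\subseteq B_R(i)}\|\nu-\nu^\Lambda\|_{TV}\to0.\tag{9}$$
This use of entropy dissipation goes back to Holley; see [Shr, LMRRW].

**Step 3: the local law and the energy.** Apply (9) with $\Lambda=B_{R-1}(i)$, and let $r<R$. When $B_R(i)$ is a tree, the resampled spins on $B_r(i)$ have the free law tilted by $\exp(\sum_{u\in S_r(i)}h_u^R(Y)x_u)$. By Step 2 and Lemma 5, these fields vanish in probability as $n\to\infty$ and then $R\to\infty$.

Therefore $(G,Y)$ converges locally in distribution to $(\mathcal T,x)$ with $x\sim\mu$. The degrees are uniformly integrable, so
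$$\mathbb E\sum_{uj\in E}\log(1+\tau Y_uY_j)=\frac{dI}2n+o(n),\qquad I:=\sum_\pm\frac{1\pm\tau}2\log(1\pm\tau).\tag{10}$$

**Step 4: the entropy.** We claim that
$$H(Y\mid G)\ge n\Big(\log2-\frac{dI}2\Big)-o(n).\tag{11}$$
We use percolative entropy, as in [AP]. Give the vertices independent uniform ranks in $[0,1]$, and let $U$ be the set of vertices ranked below the root. By the chain rule,
$$n^{-1}H(Y\mid G)=H(Y_i\mid Y_U,U,i,G).$$
On the tree, put $U'=U\cap B_{R-1}$ and $e_R=H(x_o\mid x_{U'},U',\mathcal T)$. Recall that the conditional entropy of a binary variable is uniformly continuous in the total variation distance of the joint law.

Conditioning also on all spins outside $B_{R-1}(i)$ can only reduce entropy. Apply (9) with $\Lambda=B_{R-1}(i)\setminus U$, then Step 3, and then (2). This gives
$$\liminf_n n^{-1}H(Y\mid G)\ge H(x_o\mid x_{U'},x_{S_R},U',\mathcal T)\ge e_R-o_R(1),$$
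where $o_R(1)\to0$ as $R\to\infty$.

It remains to show $e_R\ge\log2-dI/2$. Take uniform spins $z\in\{\pm1\}^n$, and a graph $G'$ with conditionally independent edges of probability $d(1+\tau z_uz_j)/n$. The mutual information between $z$ and $G'$ is at most
$$\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(G'\mid z)\,\big\|\,G(n,d/n)\big)=ndI/2+O(1).$$
So $H(z\mid G')\ge n(\log2-dI/2)-O(1)$. On the other hand, $(G',z)$ converges locally to $(\mathcal T,x)$. Applying the chain rule and dropping all conditioning outside $B_{R-1}(i)$ gives $H(z\mid G')\le ne_R+o(n)$. This proves (11).

**Step 5: domination.** Write $X=X_{t_0}$. By (7), both (10) and (11) hold with $X$ in place of $Y$. For (10), use the bounded second moment of the degrees. For (11), note that a random subset of $[n]$ with expected size $o(n)$ has entropy $o(n)$. Also $\mathbb EM(X)^2/n=o(n)$.

Let $\nu_X$ be the law of $X$ given $G$, and put $\zeta=\log(\nu_X(X)/w(X))$. Then
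$$\mathbb E\zeta=-H(X\mid G)-\mathbb E\log w(X)\le o(n).$$
For any deterministic set $\mathcal A$ of configurations,
$$\mathbb P(\zeta\le-y,\ X\in\mathcal A)\le e^{-y}\,\mathbb E\,w(\mathcal A).$$

By (7) and (5), a shrinking neighbourhood of the zero signature gives a set $\mathcal A$ with $\mathbb P(X\in\mathcal A)\to1$ and $\mathbb E\,w(\mathcal A)\le e^{o(n)}$. So $\zeta_-/n\to0$ in probability. Taking $\mathcal A=\{\pm1\}^n$, whose expected weight is at most $e^{Cn}$, shows that $\zeta_-/n$ is uniformly integrable. Hence $\mathbb E\zeta_-=o(n)$, and therefore $\mathbb E\zeta_+=o(n)$.

The part of $\nu_X$ on which $\zeta\le cn/2$ is dominated by $e^{cn/2}w$. Since $w$ is invariant, this domination persists at all later times. So for all $t\ge t_0$,
$$\mathbb P(X_t\in\Gamma)\le\mathbb P(\zeta>cn/2)+e^{cn/2}\,\mathbb E\,w(\Gamma)=o(1).\qquad∎$$

## 6. Proof of Theorem 1

**Part (b).** If $\kappa<1$, then (5) shows that $\{\operatorname{ov}\ge\varepsilon\}$ has exponentially small expected weight. Apply Proposition 8 for $t\ge t_0$, and (7) for $t\le t_0$.

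**Part (a).** Fix $G$. The conditional mean and variance of $x_i$ under $\pi$ are
$$\tilde m_i=\tanh\Big(\beta\sum_{j\sim i}x_j-\frac\gamma n(M-x_i)\Big),\qquad\tilde V_i=1-\tilde m_i^2.$$
With the local rule from Proposition 6, define
$$F=\sum_ja_j(x_j-\tilde m_j),\qquad\Psi=\sum_ia_i\tilde V_i\,\partial_iF.$$

*$\Psi$ is negative on typical configurations.* Let $i$ be active. Only boundedly many $j$ lie within distance $r$ of $i$. For every other $j$,
$$\partial_i[a_j(x_j-\tilde m_j)]=\frac\gamma na_j\tilde V_j+O(n^{-2}).$$
Hence $|\partial_iF|\le C$ for active $i$, and $|F|,|\Psi|\le Cn$. Since $|\tilde m_j-m_j|\le|\gamma|(|M|+1)/n$, we also get
$$\Psi=\sum_i\psi_i+\frac\gamma n\Big(\sum_ia_iV_i\Big)^2+O(|M|+1).\tag{12}$$
These constants do not depend on $G$ or $x$. Fix $\delta$ so small that $\Psi\le-c_0n/2$ on all $\delta$-typical configurations, for large $n$. Take $\varepsilon$ and $\Gamma$ from Proposition 7.

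*A functional inequality.* We claim that every function $f$ satisfies
$$-\pi(f^2\Psi)\le\pi(f^2)+Cn\,\mathcal E(f).\tag{13}$$
Since $a_i$ does not depend on $x_i$, conditioning on the other spins gives $\pi(Fh)=\sum_i\pi(a_i\tilde V_i\,\partial_ih)$ for every function $h$. Take $h=Ff^2$. If $x^i$ denotes $x$ with spin $i$ flipped, then
$$\partial_i(Ff^2)=f^2\partial_iF+F(x^i)\,\partial_i(f^2),\qquad|\partial_i(f^2)|\le2|f||\partial_if|+2(\partial_if)^2.$$
For active $i$ we have $|F(x^i)|\le|F(x)|+C$. Therefore
$$\begin{aligned}
\pi(F^2f^2)&\le\pi(f^2\Psi)+C\sum_i\pi\Big(\tilde V_i(|F|+1)\big(|f||\partial_if|+(\partial_if)^2\big)\Big)\\
&\le\pi(f^2\Psi)+C\sqrt{n\,\pi\big((F^2+1)f^2\big)\,\mathcal E(f)}+Cn\,\mathcal E(f)\\
&\le\pi(f^2\Psi)+\pi\big((F^2+1)f^2\big)+C'n\,\mathcal E(f).
\end{aligned}$$
Cancelling $\pi(F^2f^2)$ proves (13).

*Conclusion.* Let $\chi$ equal $1$ where $\operatorname{ov}\le\varepsilon$, equal $0$ where $\operatorname{ov}\ge2\varepsilon$, and be linear in $\operatorname{ov}$ in between. Then $|\partial_i\chi|\le C/n$.

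Let $\nu_t$ be the law of $X_t$ given $G$. Put $g_t=\sqrt{\nu_t/\pi}$ and $f=\chi g_t$. Then $\pi(f^2)\le1$ and $\mathcal E(f)\le2\mathcal E(g_t)+C/n$. Every configuration in the support of $\chi$ is either $\delta$-typical or in $\Gamma$, so
$$-\pi(f^2\Psi)=-\nu_t(\chi^2\Psi)\ge\frac{c_0n}2\,\nu_t(\operatorname{ov}\le\varepsilon)-Cn\,\nu_t(\Gamma).$$
Combining this with (13) gives
$$\nu_t(\operatorname{ov}\le\varepsilon)\le C\big(\nu_t(\Gamma)+\mathcal E(g_t)+1/n\big).$$
Average over $G$ and over time. By (1) and Proposition 8,
$$\frac1{T_n}\int_0^{T_n}\mathbb P(\operatorname{ov}(X_t)\le\varepsilon)\,dt\le\frac{t_0+Cn}{T_n}+o(1)\to0.\qquad∎$$

## 7. Proof of Theorem 2

Let $M_*=\sum_i\deg(i)x_i$. The definition of modularity gives
$$2|E|\operatorname{mod}(x)=\sum_{ij\in E}x_ix_j-\frac{M_*^2}{4|E|}.$$
So the penalty in $w$ becomes $\beta M_*^2/(4|E|)$, taken to be zero if $E$ is empty. In the definition of typicality, replace $M$ by $M_*$ and $\sum_ia_iV_i$ by $\sum_i\deg(i)a_iV_i$. Sections 2 and 3 are unchanged. The penalty enters the rest of the proof in three places.

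**The gap.** The new statistics also change by $O(1)$ when an edge is added. Their $\mathbb P_x$-means are $o(n)$ when $s(x)\to0$, by Proposition 6 and uniform integrability of the degrees. So (6) still holds, with the same measure $\mathbb P_x$ as before.

Dropping the penalty bounds $w$ by the weight with $\gamma=0$, for which the estimate (5) remains valid, though $b$ may be negative. This is all that Step 5 of Proposition 8 needs. After shrinking $\eta$, it also handles the part of $\Gamma$ with $|\bar s|\le\eta$.

For the other part, use $-\beta M_*^2/(4|E|)\le-\lambda M_*+\lambda^2|E|/\beta$, valid for all real $\lambda$. This gives
$$2^nw(x)\le\prod_{ij\in E}(1+\tau x_ix_j)e^{-\lambda(x_i+x_j)+\lambda^2/\beta}.$$
For two independent spins of mean $\bar s$, one factor has mean
$$e^{\lambda^2/\beta}\big[(1+\tau)(\cosh\lambda-\bar s\sinh\lambda)^2-\tau(1-\bar s^2)\big].$$
Choose $\lambda=\tau\bar s/(1+\tau)$. Since $\beta\ge\tau$ and $\cosh\lambda-\bar s\sinh\lambda\le e^{-\bar s\lambda+\lambda^2/2}$, this mean is at most
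$$(1+\tau)e^{-\tau\bar s^2/(1+\tau)}-\tau(1-\bar s^2)\le1+\tau^2\bar s^4/2.$$
Replacing $\bar s$ by the actual community means changes the mean of the factor by $O(\operatorname{ov})$. So (5) also holds with $J$ replaced by
$$\frac{d\tau^2\bar s^4}4-\frac{\bar s^2}2+C\operatorname{ov}\le-\frac{\bar s^2}4+C\operatorname{ov}.$$
For small $\varepsilon$, this is bounded above by a negative constant when $|\bar s|\ge\eta$ and $\operatorname{ov}\le2\varepsilon$. Proposition 7 follows.

**The initial coupling.** The penalty shifts the field at $i$ by at most $\beta\deg(i)(|M_*|+\Delta)/(2|E|)$. Step 1 of Proposition 8 therefore gives
$$N_t'\le C\Delta N_t+\beta\big(\mathbb E|M_*(Y_t)|+\Delta\big),$$
and (7) follows from (8) as before. The penalty is at most $\beta|M_*|/2$, so its expectation at time $t_0$ is $o(n)$. Proposition 8 follows.

**The escape.** Work on the event $|E|\ge dn/4$, whose probability tends to one. Active vertices have degree at most $D$, so the bounds on $F$, $\partial_iF$ and $\Psi$ are unchanged. Equation (12) becomes
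$$\Psi=\sum_i\psi_i+\frac\beta{2|E|}\Big(\sum_i\deg(i)a_iV_i\Big)^2+O(|M_*|+1).$$
The rest of the proof of Theorem 1(a) applies without change. ∎
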